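# The infinite volume limit of Hopfield neural networks at all loads and temperatures: a rate of convergence

Claude

*Autonomous unpublished manuscript*

**Abstract.** The free energy of the Hopfield model with extensively many patterns was recently shown to converge, but the speed of convergence was left open. We prove that a network of $N$ neurons at inverse temperature $\beta$ has quenched pressure within $C(1+\beta)^2N^{-1/3}\log N$ of the limit. No assumption is made on the order parameters.

(i) The bound holds at every positive load and every temperature, for binary patterns and for mixtures of binary and Gaussian ones. It also gives a rate for the ground-state energy.

(ii) The proof compares two networks of different sizes through a sum rule. A multiscale estimate on the susceptibility controls the remainder.

**Keywords:** thermodynamic limit, finite-size corrections, neural networks, spin glasses

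## 1 Introduction

The statistical mechanics of the Hopfield model [17] goes back to Amit, Gutfreund and Sompolinsky [3]. At high storage the model is equivalent to a bipartite spin glass with non-convex covariance, so the Guerra–Toninelli argument [15] for the thermodynamic limit does not apply. Agliari, Barra, Bianco, Fachechi and Pallara [1] obtained the limit under a self-averaging hypothesis on the order parameters, which confines their result to the replica-symmetric regime. That hypothesis has since been removed [2, 6].

Here we ask how far a finite network is from the limit, and we give a bound valid on the whole phase diagram. Sec. 2 contains the definitions and the results we quote. Sec. 3 states our results, Sec. 4 proves them, and Sec. 5 discusses them. App. A contains the universality estimate.

**State of the art and new results.** The closest earlier work falls into two groups.

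*i) The Hopfield model.* Talagrand [19] proved the replica-symmetric formula in part of the phase diagram. For Gaussian patterns, a formula at all temperatures was given in [9]. For binary patterns, Barra and Durante [6] proved that the limit exists, and Ali, Boursier, Chen, Ho, Issa and Mourrat [2] identified it. We know of no rate of convergence valid at all loads and temperatures.

*ii) Gaussian spin glasses.* Aronow and Lopatto [4] obtained a rate for the Sherrington–Kirkpatrick model. They applied the Brascamp–Lieb inequality to the disorder conditioned on a spin configuration. This idea was carried to non-convex models in [7, 10, 12, 16], following the programme of [18]. Under a hierarchical field of strength $\varepsilon$, the remainder is bounded in [10, 12] by $(N\varepsilon)^{-1/3}$. This gives the rate $N^{-1/4}$ for multi-species Ising models [10]; see also [7].

Our contributions are the following.

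*a) A rate for the Hopfield model.* We obtain $N^{-1/3}\log N$, with explicit dependence on $\beta$. The same bound holds for the difference between binary and mixed binary–Gaussian patterns, without the non-condensation hypothesis of [1, App. A].

*b) A smaller remainder.* We improve $(N\varepsilon)^{-1/3}$ to $(N\varepsilon)^{-1/2}$, up to logarithms, at the value of $\varepsilon$ that we use. The new step is Lemma 2.

Several ingredients are borrowed. The hierarchical field is Guerra's [14]. Adaptive interpolation is due to Barbier and Macris [5], and secant velocities appear in [10]. The restriction to fixed magnetizations comes from [7]. Lemma 1 is a discrete form of the covariance decay of stochastic localization [13]. Retaining the patterns with large hidden variables, and reducing them to one by concavity in the squared field, is the strategy of [2]. There the number of retained patterns stays fixed as $N\to\infty$, whereas here it grows like a power of $N$.

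## 2 Hopfield networks: definitions and related models

Fix $0<\alpha_0<\alpha_1$ and $\kappa\ge2$. The constants $C,c>0$ depend only on these three numbers and may change from line to line. We write $|\cdot|$ for the Euclidean norm, $|\cdot|_1$ for the $\ell^1$ norm and $\|\cdot\|$ for the operator norm.

**Definition 1 (Hopfield network).** Let $\eta$ be uniform on $\{\pm1\}^N$. Let $\xi^\mu_i$, for $i\le N$ and $\mu\le K$, be independent of each other and of $\eta$, with
$$\mathbb E\xi^\mu_i=\mathbb E(\xi^\mu_i)^3=0,\qquad \mathbb E(\xi^\mu_i)^2=1,\qquad \mathbb E e^{(\xi_i^\mu)^2/\kappa^2}\le2 .$$
Let $\Xi$ be the matrix with columns $\eta,\xi^1,\dots,\xi^K$. The partition function, quenched pressure and ground-state energy (with reversed sign) are
$$Z=\sum_{\sigma\in\{\pm1\}^N}e^{\frac{\beta}{2N}|\Xi^\top\sigma|^2},\qquad A_{N,K}(\beta)=\frac1N\mathbb E\log Z,\qquad e_{N,K}=\mathbb E\max_\sigma\frac{|\Xi^\top\sigma|^2}{2N^2}.$$
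We always assume $K/N\in[\alpha_0,\alpha_1]$.

**Remark 1.** Binary $\xi^\mu_i$ give the standard Hopfield model. Gaussian $\xi^\mu_i$ give the model of [1].

The following theorem is used only to name the limit.

**Theorem 1 (Ali–Boursier–Chen–Ho–Issa–Mourrat [2, Thm. 1.1]).** *For binary patterns, $\beta>0$ and $K/N\to\alpha>0$, the pressure converges to*
$$A(\alpha,\beta)=\log2+\sup_{r>0,\ 0\le h\le\beta}\ \inf_{\mu}\Big\{\alpha\log r-\frac{\alpha(r^2-1)}2-\frac{h^2}{2\beta}+\phi(0,h)+\frac\alpha2\int_0^1\Big(\frac1{D_\mu(x)}-\frac1{1-x}\Big)dx\Big\}.$$
*Here $\mu$ ranges over probability measures with compact support in $[0,1)$, and $D_\mu(x)=\int_x^1\mu([0,s])\,ds$. The function $\phi$ solves $-\partial_s\phi=\frac{\alpha\beta r^2}{2}\big(\partial_x^2\phi+\mu([0,s])(\partial_x\phi)^2\big)$ with $\phi(1,x)=\log\cosh x$.*

We also use three standard facts.

- **Brascamp–Lieb [8].** Under a density proportional to $e^{-U}$ with $\nabla^2U>0$, one has $\operatorname{Var}f\le\mathbb E[\nabla f\cdot(\nabla^2U)^{-1}\nabla f]$.
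- **Gaussian concentration.** An $L$-Lipschitz function $f$ of a standard Gaussian vector satisfies $\log\mathbb Ee^{\lambda(f-\mathbb Ef)}\le\lambda^2L^2/2$.
- **Operator norms [20, Thm. 4.6.1].** A matrix $Y$ made of $r$ columns of $\Xi$ satisfies
$$\mathbb P\big(\|Y\|>\sqrt N+C(\sqrt r+u)\big)\le2e^{-u^2}.\tag{2.1}$$

In particular $\mathbb E\|\Xi\|^4\le CN^2$ and $0\le A_{N,K}(\beta)\le C(1+\beta)$.

We now introduce the Gaussian models through which the comparison passes. Fix an integer $d\ge3$, and put $k=d^2$ and $\zeta_l=l/k$. Unless stated otherwise, the levels $j,l$ run over $\{d,\dots,k-1\}$.

**Definition 2 (Bipartite system).** A system is a nonzero finite measure $\nu$ on $\{(\sigma,z)\in\mathbb R^N\times\mathbb R^K:|\sigma|^2=|z|^2=N\}$. It is *homogeneous* if some group of pairs of orthogonal matrices preserves $\nu$ and acts transitively on its support.

For $t\ge0$ and $a,b\in\mathbb R_+^{k-d}$, let
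$$H=\sqrt{t/N}\,\sigma\cdot Gz+\sum_l\big(\sqrt{a_l}\,g_l\cdot\sigma+\sqrt{b_l}\,\hat g_l\cdot z\big),$$
where $G,g_l,\hat g_l$ have independent standard Gaussian entries. Define
$$X_{k-1}=\log\int e^Hd\nu,\qquad X_{l-1}=\frac1{\zeta_l}\log\mathbb E_le^{\zeta_lX_l},\qquad P(t,a,b)=\frac{X_{d-1}}N .$$
Here $\mathbb E_l$ integrates $(g_l,\hat g_l)$, and also $G$ when $l=d$.

Write $Z_\nu(t)=\int e^{\sqrt{t/N}\sigma\cdot Gz}d\nu$. Then $NP(t,0,0)=d\log\mathbb EZ_\nu(t)^{1/d}$. Since $\log Z_\nu(t)$ is $\sqrt{tN}$-Lipschitz in $G$,
$$0\le P(t,0,0)-\frac1N\mathbb E\log Z_\nu(t)\le\frac t{2d}.\tag{2.2}$$

**Definition 3 (Slices).** Partition the sites into blocks of sizes $N_i$ and fix the magnetization $m_i$ of each block. The resulting set $S\subset\{\pm1\}^N$ is a *product of slices*, and we put
$$m(S)=\Big(\sum_i N_im_i^2/N\Big)^{1/2}.$$
With one block, $S$ is a *slice*. The system associated with $S$ is the counting measure on $S$ times the uniform probability on $\{z\in\mathbb R^K:|z|^2=N\}$. It is homogeneous under permutations within blocks and rotations of $z$.

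## 3 Main results: finite-size corrections on the whole phase diagram

**Theorem 2 (Comparison of two sizes).** *Consider two networks as in Def. 1, with parameters $(N,K)$ and $(\tilde N,\tilde K)$ and possibly different pattern laws. Let $n=\min(N,\tilde N)\ge2$. For every $\beta>0$,*
$$\big|A_{N,K}(\beta)-\tilde A_{\tilde N,\tilde K}(\beta)\big|\le C(1+\beta)^2\,\frac{\log n}{n^{1/3}}+C\beta\Big|\frac KN-\frac{\tilde K}{\tilde N}\Big| .$$

The pressures therefore form a Cauchy sequence when $K/N\to\alpha$. This proves, independently of Theorem 1, that the limit exists and does not depend on the law of the $\xi^\mu_i$. Taking the second network binary and letting $\tilde N\to\infty$ gives the following.

**Corollary 1 (Rate of convergence).** *For all $\alpha\in[\alpha_0,\alpha_1]$, $\beta>0$ and $N\ge2$,*
$$\big|A_{N,K}(\beta)-A(\alpha,\beta)\big|\le C(1+\beta)^2\,\frac{\log N}{N^{1/3}}+C\beta\Big|\frac KN-\alpha\Big| .$$

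**Corollary 2 (Zero temperature).** *The limit $e(\alpha)=\lim_{\beta\to\infty}A(\alpha,\beta)/\beta$ exists, and*
$$|e_{N,K}-e(\alpha)|\le C\,\frac{\sqrt{\log N}}{N^{1/6}}+C\Big|\frac KN-\alpha\Big| .$$

## 4 Interpolation scheme and proof of the main theorem

Throughout this section we assume
$$N,\tilde N\ge(d\log d)^3 .\tag{4.1}$$
Secs. 4.1–4.4 compare two bipartite systems with an error of order $1/d$. Sec. 4.5 transfers this comparison to the Hopfield model.

### 4.1 A sum rule for two systems of different sizes

Let $\mathbb Q$ be the law of the Gaussian variables and of $(\sigma,z)$ with density
$$\exp\Big(H-X_{k-1}+\sum_l\zeta_l(X_l-X_{l-1})\Big)=\exp\Big(H-\frac1k\sum_jX_j-\zeta_dX_{d-1}\Big)\tag{4.2}$$
with respect to the product of the Gaussian measure and $\nu$. We write $\langle\cdot\rangle$ for its expectation.

Let $\mathcal F_j$ be generated by the Gaussian variables of levels up to $j$. The field $\mathcal F_{d-1}$ is trivial, and $\mathcal F_k$ also contains $(\sigma,z)$. Given $\mathcal F_{l-1}$, the variables of level $l$ have density $e^{\zeta_l(X_l-X_{l-1})}$ with respect to the Gaussian measure.

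We write $\langle\cdot\rangle_j$, $\operatorname{Var}_j$ and $\operatorname{Cov}_j$ for two replicas that share $\mathcal F_j$ and are conditionally independent given it. Their overlaps are $q=\sigma\cdot\sigma'/N$ and $p=z\cdot z'/N$. Put
$$M_j=\langle\sigma|\mathcal F_j\rangle,\qquad q_j=\langle q\rangle_j=\langle|M_j|^2\rangle/N,\qquad p_j=\langle p\rangle_j .$$
Since $M_j$ is a martingale, $q_j$ is nondecreasing in $j$ and lies in $[0,1]$. The same holds for $p_j$.

For $j\ge l$ we have $\nabla_{g_l}X_j=\sqrt{a_l}M_j$. Gaussian integration by parts against (4.2) gives
$$\langle g_l\cdot\sigma\rangle=\sqrt{a_l}\,\Big\langle\sigma\cdot\Big(\sigma-\frac1k\sum_{j\ge l}M_j\Big)\Big\rangle .$$
The same computation applies to $\hat g_l$ and $G$. Hence
$$\partial_{a_l}P=\frac12-\frac1{2k}\sum_{j\ge l}q_j,\qquad\partial_{b_l}P=\frac12-\frac1{2k}\sum_{j\ge l}p_j,\qquad\partial_tP=\frac12-\frac1{2k}\sum_j\langle qp\rangle_j.\tag{4.3}$$

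**Proposition 1 (Sum rule).** *Consider two systems, mark the quantities of the second with a tilde, and put $D=P-\tilde P$. For every $t>0$ there is a curve $(a(s),b(s))_{0\le s\le t}$ with nondecreasing coordinates such that*
$$a_l(0)=b_l(0)=\frac1{l\,d\log d},\qquad |a(s)|_1,\ |b(s)|_1\le s+\frac Cd,$$
*and*
$$D\big(t,a(0),b(0)\big)=D\big(0,a(t),b(t)\big)-\frac1{2k}\int_0^t\sum_j\Big(\operatorname{Cov}_j(q,p)-\widetilde{\operatorname{Cov}}_j(q,p)\Big)ds.\tag{4.4}$$
*The integrand is evaluated at $(t-s,a(s),b(s))$.*

*Proof.* Put $u_j=(q_j+\tilde q_j)/2$ and $v_j=(p_j+\tilde p_j)/2$ for $j\ge d$, and $u_{d-1}=v_{d-1}=0$. Evaluate these at $(t-s,a,b)$ and consider the system
$$\dot a_l=v_l-v_{l-1},\qquad\dot b_l=u_l-u_{l-1}.$$
The right-hand sides are continuous and nonnegative, and each sums over $l$ to at most $1$. Peano's theorem gives a solution on $[0,t]$. The bounds on the norms follow from $\sum_l1/l\le C\log d$.

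By (4.3),
$$\frac d{ds}D\big(t-s,a(s),b(s)\big)=\frac1{2k}\sum_j\Big[\langle qp\rangle_j-\widetilde{\langle qp\rangle}_j-v_j(q_j-\tilde q_j)-u_j(p_j-\tilde p_j)\Big].$$
Finally, $v_j(q_j-\tilde q_j)+u_j(p_j-\tilde p_j)=q_jp_j-\tilde q_j\tilde p_j$. ∎

Along this curve,
$$\zeta_la_l\ge\tau,\qquad\zeta_lb_l\ge\tau,\qquad\text{where }\ \tau=\frac1{d^3\log d}.\tag{4.5}$$
We assume (4.5) in Secs. 4.2 and 4.3. By (4.1), $N\tau\ge\log^2d\ge1$. We treat the variable $\sigma$. The only property of $\sigma$ used is $|\sigma|^2=N$, so the results hold for $z$ as well.

### 4.2 Flow of the susceptibility along the hierarchy

Add a term $h\cdot\sigma$ to $H$. At $h=0$ we have $\nabla_hX_j=M_j$. We define the susceptibility $W_j=\nabla_h^2X_j$ and the covariance $\Sigma_j=\operatorname{Cov}(\sigma|\mathcal F_j)$.

Differentiating the recursion twice gives
$$W_{l-1}=\langle W_l|\mathcal F_{l-1}\rangle+\zeta_l\operatorname{Cov}(M_l|\mathcal F_{l-1}),\qquad d\le l\le k,\tag{4.6}$$
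with $M_k=\sigma$ and $W_k=0$. Summing over the levels and using the orthogonality of martingale increments, we get
$$\zeta_{j+1}\Sigma_j\le W_j\le\Sigma_j\le N\,\mathrm{Id}.\tag{4.7}$$

**Lemma 1.** *For $d\le l\le k-1$,*
$$\operatorname{Cov}(M_l|\mathcal F_{l-1})\ge a_lW_{l-1}^2(\mathrm{Id}+\zeta_la_lW_{l-1})^{-1}.\tag{4.8}$$
*Moreover, if $d-1\le i<j\le k-1$ and $v$ is a bounded $\mathcal F_i$-measurable vector, then*
$$\langle v\cdot W_jv\rangle\le\frac{\langle|v|^2\rangle}{\tau(j-i)}.\tag{4.9}$$

*Proof.* Condition on $\mathcal F_{l-1}$. The function $X_l$ depends on $h$ and $g_l$ only through $h'=h+\sqrt{a_l}g_l$. Take $h'$ as the integration variable. Then $h$ appears only in the Gaussian weight $e^{-|h'-h|^2/2a_l}$, so for a function $f$ of $h'$ and of the other variables of level $l$,
$$\nabla_h\langle f|\mathcal F_{l-1}\rangle=a_l^{-1/2}\operatorname{Cov}(f,g_l|\mathcal F_{l-1}).$$
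Differentiating the normalization gives $\langle h'|\mathcal F_{l-1}\rangle=h+\zeta_la_lM_{l-1}$. The choices $f=h'$ and $f=M_l$ now yield
$$\operatorname{Cov}(g_l|\mathcal F_{l-1})=\mathrm{Id}+\zeta_la_lW_{l-1},\qquad\operatorname{Cov}(M_l,g_l|\mathcal F_{l-1})=\sqrt{a_l}\,W_{l-1}.$$
The covariance of $M_l$ dominates that of its linear regression on $g_l$. This is (4.8).

Inserting (4.8) in (4.6) and using (4.5), we obtain
$$\langle W_l|\mathcal F_{l-1}\rangle\le\varphi(W_{l-1}),\qquad\varphi(x)=\frac x{1+\tau x}.$$
Take $|v|=1$ and put $f_l=\langle v\cdot W_lv|\mathcal F_i\rangle$. The function $\varphi$ is concave. Jensen's inequality, applied to the spectral measure and to the expectation, gives $f_l\le\varphi(f_{l-1})$ for $l>i$. Hence $1/f_l\ge1/f_{l-1}+\tau$, and (4.9) follows. ∎

We need to bound $W_j$ in the direction $M_j$. Inequality (4.9) does not apply directly, because $M_j$ is only known at level $j$. We therefore split $M_j$ according to when each part was revealed. Recent parts are short, and old parts have had many levels over which to decay.

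**Lemma 2.** *Put $\chi_j=\langle M_j\cdot W_jM_j\rangle/N^2$ and $\chi_j'=\langle\operatorname{tr}\Sigma_jW_j\rangle/N^2$. Then*
$$\sum_j(\chi_j+\chi'_j)\le C .$$

*Proof.* Let $s_*=\lceil\log_2k\rceil$ and $i_s=i_s(j)=\max(j-2^s,d-1)$. Then
$$M_j=(M_j-M_{j-1})+\sum_{s=0}^{s_*-1}(M_{i_s}-M_{i_{s+1}})+M_{d-1}.$$
We estimate each term in the seminorm $[v]=\big(\sum_j\langle v_j\cdot W_jv_j\rangle\big)^{1/2}$.

For the first term, (4.7) gives $[v]^2\le N^2\sum_j(q_j-q_{j-1})\le N^2$.

The term of index $s$ is $\mathcal F_{i_s}$-measurable and vanishes unless $j-i_s=2^s$. By (4.9),
$$[v]^2\le\frac N{\tau2^s}\sum_j\big(q_{i_s(j)}-q_{i_{s+1}(j)}\big)\le\frac N\tau .$$
The last step holds because an increment $q_l-q_{l-1}$ occurs only when $2^s\le j-l<2^{s+1}$, hence at most $2^s$ times.

For the last term, (4.9) with $i=d-1$ gives $[v]^2\le(1+\log k)N/\tau$.

By the triangle inequality,
$$\Big(\sum_j\chi_j\Big)^{1/2}\le1+\frac{C\log d}{\sqrt{N\tau}}\le C .$$

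Next let $l=j+1\le k-1$. Taking the trace in (4.8) and using $\|W_j\|\le N$, we get
$$a_l\langle\operatorname{tr}W_j^2\rangle\le(1+\zeta_la_lN)\,N(q_l-q_j).$$
Together with (4.7), this gives
$$\chi'_j\le\frac{\langle\operatorname{tr}W_j^2\rangle}{\zeta_lN^2}\le\Big(1+\frac1{N\tau}\Big)(q_l-q_j)\le2(q_l-q_j).$$
Since $\chi'_{k-1}\le1$, we conclude that $\sum_j\chi'_j\le3$. ∎

### 4.3 Control of the overlap fluctuations and of the remainder

**Proposition 2.** *For a homogeneous system satisfying (4.1) and (4.5),*
$$\frac1k\sum_j\big(\operatorname{Var}_jq+\operatorname{Var}_jp\big)\le\frac Cd .$$

*Proof.* Put $R_j=|M_j|^2/N$. Given $\mathcal F_j$, the overlap $q$ has mean $R_j$ and variance $(\operatorname{tr}\Sigma_j^2+2M_j\cdot\Sigma_jM_j)/N^2$. By (4.7), $\Sigma_j\le dW_j$, so
$$\operatorname{Var}_jq\le\operatorname{Var}R_j+d(\chi_j'+2\chi_j).\tag{4.10}$$

Split the levels into $d-1$ windows of $d$ consecutive levels. Fix a window $J$ and put $T=\sum_{j\in J}|M_j|^2$. Let $Y$ collect all the Gaussian variables. By (4.2), given $(\sigma,z)$ the vector $Y$ has density proportional to $e^{-U}$, where
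$$U(Y)=\tfrac12|Y|^2-H+\frac1k\sum_jX_j(Y).$$
The function $H$ is linear in $Y$, and each $X_j$ is convex by Hölder's inequality. Hence $\nabla^2U\ge\mathrm{Id}+k^{-1}\sum_{j\in J}\nabla^2X_j$.

We have $M_j=a_d^{-1/2}\nabla_{g_d}X_j$. Let $e_j$ be the vector whose $g_d$-component is $a_d^{-1/2}M_j$ and whose other components vanish. Then
$$\nabla|M_j|^2=2(\nabla^2X_j)e_j,\qquad e_j\cdot(\nabla^2X_j)e_j=M_j\cdot W_jM_j .$$
For every vector $w$, the Cauchy–Schwarz inequality gives
$$(w\cdot\nabla T)^2\le4k\,\big(w\cdot(\nabla^2U)w\big)\sum_{j\in J}M_j\cdot W_jM_j .$$
Take $w=(\nabla^2U)^{-1}\nabla T$ and apply the Brascamp–Lieb inequality. This bounds $\operatorname{Var}(T|\sigma,z)$ by the conditional expectation of $4k\sum_{j\in J}M_j\cdot W_jM_j$.

An element $(O,\hat O)$ of the symmetry group acts by
$$(\sigma,z,G,g_l,\hat g_l)\mapsto(O\sigma,\hat Oz,OG\hat O^\top,Og_l,\hat O\hat g_l).$$
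This action preserves $\mathbb Q$ and $T$. By transitivity, $\langle T|\sigma,z\rangle$ is constant. The window average $R_J=T/(Nd)$ therefore satisfies
$$\operatorname{Var}R_J\le4\sum_{j\in J}\chi_j .$$

Let $\Delta_J$ be the increase of $q_j$ over $J$. For $i,j\in J$ we have $|R_j-R_i|\le2|M_j-M_i|/\sqrt N$, so $\langle(R_j-R_i)^2\rangle\le4\Delta_J$. It follows that
$$\operatorname{Var}R_j\le8\sum_{i\in J}\chi_i+8\Delta_J\qquad(j\in J).$$
Sum over $j$, and use $\sum_J\Delta_J\le1$, (4.10) and Lemma 2. This gives $\sum_j\operatorname{Var}_jq\le Cd$. The proof for $p$ is the same, and $k=d^2$. ∎

By Proposition 2, the integral term in (4.4) is at most $Ct/d$ in absolute value. By (4.3), removing the initial fields $a(0),b(0)$ costs at most $C/d$. Hence, for two homogeneous systems,
$$\big|D(t,0,0)-D(0,a,b)\big|\le\frac{C(1+t)}d\tag{4.11}$$
for some $a,b$ with positive coordinates and $|a|_1,|b|_1\le t+C$.

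### 4.4 The one-body terms

For the system associated with a product of slices $S$, the two layers decouple at $t=0$:
$$P(0,a,b)=P^{\rm vis}_S(a)+P^{\rm hid}_{N,K}(b).$$
We compare each term with that of a product measure. The recursion of Def. 2 makes sense for any measure $\nu$ for which it is finite. It is monotone in $\nu$ and additive over products.

**Lemma 3.** *If $\nu$ is restricted to a set $E$, the new value $X^E_{d-1}$ satisfies $X^E_{d-1}\ge X_{d-1}+d\log\mathbb Q(E)$.*

*Proof.* Put $V_l=\exp(\zeta_{l+1}(X^E_l-X_l))\in[0,1]$. Then $V_{k-1}=\mathbb Q(E|\mathcal F_{k-1})$, and
$$V_{l-1}=\big\langle V_l^{\zeta_l/\zeta_{l+1}}\big|\mathcal F_{l-1}\big\rangle\ge\langle V_l|\mathcal F_{l-1}\rangle .$$
Thus $V_{d-1}\ge\mathbb Q(E)$, and $\zeta_d=1/d$. ∎

**Lemma 4 (Visible layer).** *Let $S\subset\{\pm1\}^N$ be a product of slices and $m=m(S)$. Let $\tilde S\subset\{\pm1\}^{\tilde N}$ be the slice whose magnetization $\tilde m$ is the largest attainable value not exceeding $m$. Then*
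$$P^{\rm vis}_S(a)\le P^{\rm vis}_{\tilde S}(a)+C(1+|a|_1)/d .$$

*Proof.* Let $\Phi(h)$ be the result of the recursion for a single spin, started from $\log2\cosh(h+\sum_l\sqrt{a_l}g_l)$. Each step solves $\partial_s\phi=(\phi''+\zeta_l\phi'^2)/2$ for a time $a_l$, and $\phi$ is even and strictly convex.

The bounded odd function $w=\phi'''$ solves
$$\partial_sw=\tfrac12w''+\zeta_l\phi'w'+3\zeta_l\phi''w,$$
an equation with bounded coefficients. Initially $w\le0$ on $\mathbb R_+$, and the maximum principle on the half-line preserves this sign. So $\Phi'$ is concave on $\mathbb R_+$, with $\Phi'(0)=0$. Therefore $x\mapsto\Phi(\sqrt x)$ is concave, as was also shown in [2].

Put $\psi(x)=\inf_h[\Phi(h)-hx]$. Apply the field $\lambda m_i$ in block $i$ and drop the constraints. This gives
$$P^{\rm vis}_S(a)\le\sum_i\frac{N_i}N\big[\Phi(\lambda m_i)-\lambda m_i^2\big]\le\Phi(\lambda m)-\lambda m^2 .$$
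Optimizing over $\lambda$, we get $P^{\rm vis}_S(a)\le\psi(m)$.

For the second system, start from the whole cube in a field $h$ with $\Phi'(h)=\tilde m$. If $\tilde m=\pm1$, let $h\to\pm\infty$ instead. Under $\mathbb Q$ the spins are i.i.d. with mean $\tilde m$. The slice $\tilde S$ is then the mode of a binomial law, so $\mathbb Q(\tilde S)\ge1/(\tilde N+1)$. Lemma 3 and (4.1) give
$$P^{\rm vis}_{\tilde S}(a)\ge\psi(\tilde m)-\frac{d\log(\tilde N+1)}{\tilde N}\ge\psi(\tilde m)-\frac Cd .$$

Finally, $\psi$ is concave and $0\le\psi\le\log2+|a|_1/2$ on $[-1,1]$. Write $\tilde m=(1-\epsilon)m+\epsilon\cdot(-1)$ with $0\le\epsilon\le2/\tilde N$. Then $\psi(\tilde m)\ge(1-\epsilon)\psi(m)$, which completes the proof. ∎

**Lemma 5 (Hidden layer).** *If $K/N=\tilde K/\tilde N=\alpha$ and all $b_l>0$, then*
$$\big|P^{\rm hid}_{N,K}(b)-P^{\rm hid}_{\tilde N,\tilde K}(b)\big|\le C(1+|b|_1)/d .$$

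*Proof.* Replace the spherical measure by $(2\pi)^{-K/2}e^{-\lambda|z|^2/2}dz$. Put $\lambda_l=\lambda-\sum_{j>l}\zeta_jb_j$. When $\lambda_{d-1}>0$, Gaussian integration shows that the recursion returns $K\Gamma(\lambda)$, where
$$\Gamma(\lambda)=-\frac12\log\lambda+\sum_l\frac1{2\zeta_l}\log\frac{\lambda_l}{\lambda_{l-1}} .$$
Under the corresponding $\mathbb Q$, the coordinates of $z$ are i.i.d. centered Gaussians with variance
$$-2\Gamma'(\lambda)=\frac1\lambda+\sum_l\frac{b_l}{\lambda_l\lambda_{l-1}}.$$
This variance diverges as $\lambda_{d-1}\downarrow0$ and is at most $1/\alpha$ at $\lambda=\alpha+2|b|_1$. Fix $\lambda\le\alpha+2|b|_1$ at which it equals $1/\alpha$. This choice depends only on $\alpha$ and $b$.

Consider the shells $E_+=\{N\le|z|^2\le N+1\}$ and $E_-=\{N-1\le|z|^2\le N\}$. By Stirling's formula, each has volume $(2\pi)^{K/2}e^{K(1-\log\alpha)/2+O(\log N)}$. Also $\mathbb Q(E_-)\ge cN^{-1/2}$. The spherical average of $e^{v\cdot z}$ increases with the radius.

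Restricting to $E_+$, and then applying Lemma 3 to $E_-$, we obtain
$$K\Gamma(\lambda)\ge NP^{\rm hid}_{N,K}(b)+\tfrac K2(1-\log\alpha)-\tfrac\lambda2(N+1)-C\log N,$$
$$K\Gamma(\lambda)-Cd\log N\le NP^{\rm hid}_{N,K}(b)+\tfrac K2(1-\log\alpha)-\tfrac\lambda2(N-1)+C\log N .$$
So $P^{\rm hid}_{N,K}(b)$ is within $C(1+|b|_1)/d$ of $\alpha\Gamma(\lambda)+\frac\lambda2-\frac\alpha2(1-\log\alpha)$. This number does not depend on $N$. ∎

Combining (4.11) with Lemmas 4 and 5 gives the comparison we need.

**Proposition 3.** *Let $K/N=\tilde K/\tilde N$, and let $S,\tilde S$ be as in Lemma 4. For all $t>0$, the associated systems satisfy*
$$P_S(t,0,0)\le\tilde P_{\tilde S}(t,0,0)+C(1+t)/d .$$

### 4.5 Back to the Hopfield model

*Proof of Theorem 2.* Suppose first that $K/N=\tilde K/\tilde N=\alpha$. Let $d$ be the largest integer with $(d\log d)^3\le n$, so that $1/d\le Cn^{-1/3}\log n$. By symmetry, it suffices to prove
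$$A_{N,K}(\beta)\le\tilde A_{\tilde N,\tilde K}(\beta)+C\Delta,\qquad\Delta=\frac{(1+\beta)^2}d .\tag{4.12}$$
Both pressures lie in $[0,C(1+\beta)]$. We may therefore assume that $d$ exceeds any given constant and that $1+\beta\le d$.

Choose $C_0$ so that $\mathbb P(\|\Xi\|>C_0\sqrt N)\le2e^{-N}$, and set
$$B=\big(C_0\sqrt\beta+\sqrt{2\alpha_1+2}\big)^2,\quad B'=B+2\alpha_1+1,\quad\theta^2=\frac1{d(1+\beta)},\quad r=\Big\lceil\frac B{\theta^2}\Big\rceil,\quad\delta=\frac{1+\beta}d .$$
Then $B'\le C(1+\beta)$ and $r\le Cd(1+\beta)^2\le Cd^3$. By (4.1), for both sizes,
$$N/\log N\ge c\,d^3\log^2d .\tag{4.13}$$
In particular $r\le K$.

Let $\gamma_K$ be the standard Gaussian measure on $\mathbb R^K$, and put $\mathcal I(\rho)=\frac\alpha2\log\frac\rho\alpha-\frac{\rho-\alpha}2$. By Stirling's formula, the $\chi^2_K$ density $f$ satisfies
$$\log f(\rho N)=N\mathcal I(\rho)-\log(\rho N)+O(\log N).$$
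Moreover, $f(x+u)\ge e^{-1/2}f(x)$ for $0\le u\le1$. Hence
$$\gamma_K(\rho N\le|y|^2\le\rho N+1)\ge N^{-C}e^{N\mathcal I(\rho)}\qquad(0<\rho\le B'),\tag{4.14}$$
$$\gamma_K(i-1<|y|^2\le i)\le N^Ce^{N\mathcal I(i/N)}\qquad(i=1,2,\dots).\tag{4.15}$$

*Step 1: lower bound.* We claim that for every slice $S$ of magnetization $m$ and every $\rho\in(0,B']$,
$$A_{N,K}(\beta)\ge\frac{\beta m^2}2+\mathcal I(\rho)+P_S(\beta\rho,0,0)-C\Delta .\tag{4.16}$$

Condition on $\eta$ and keep only the configurations with $\eta\cdot\sigma=Nm$. Linearize the other $K$ patterns by the Hubbard–Stratonovich transformation. Let $\pi$ be the uniform probability on the sphere $|y|^2=\rho N$, and let $\mathcal D=\{\max_\mu|y_\mu|\le\theta\sqrt N\}$. By (4.14) and monotonicity in the radius,
$$Z\ge N^{-C}e^{N(\beta m^2/2+\mathcal I(\rho))}\sum_{\eta\cdot\sigma=Nm}\int_{\mathcal D}e^{\sqrt{\beta/N}\,\sigma\cdot\xi y}\,\pi(dy),$$
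where $\xi$ is the $N\times K$ matrix of those patterns.

By Lemma 6 of App. A, replacing $\xi$ by a Gaussian matrix $G$ changes the expected logarithm by at most $C\beta^2\theta^2B'N\le CN\Delta$. After this replacement, a gauge transformation lets us take $\eta=(1,\dots,1)$.

It remains to remove the restriction to $\mathcal D$. Let $\omega$ be the Gibbs measure of the Gaussian model without this restriction. Rotation invariance, the standard bound on spherical caps and (4.13) give
$$\mathbb E\,\omega(\mathcal D^c)=\pi(\mathcal D^c)\le2Ke^{-K\theta^2/(2\rho)}\le N^{-2}.$$
Thus $\omega(\mathcal D)\ge1/2$ except on an event of probability at most $2N^{-2}$. In every case, $\omega(\mathcal D)\ge\frac12e^{-2\sqrt{\beta\rho N}\|G\|}$. By Cauchy–Schwarz, $-\mathbb E\log\omega(\mathcal D)\le C(1+\beta)$.

Now substitute $y=\sqrt\rho\,z$ and apply (2.2) with $t=\beta\rho\le C(1+\beta)^2$. This proves (4.16).

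*Step 2: isolating the large hidden variables.* For a set $\Lambda$ of $r$ columns of $\Xi$, write $\Xi_\Lambda$ for the corresponding submatrix. Define
$$\mathcal E_\Lambda=\{\|\Xi_\Lambda\|\le(1+\delta)\sqrt N\},\qquad\mathcal E=\{\|\Xi\|\le C_0\sqrt N\}\cap\bigcap_\Lambda\mathcal E_\Lambda .$$
By (4.13), $\delta^2N\ge c\,r\log N\log^2d$. So (2.1) and a union bound give $\mathbb P(\mathcal E^c)\le N^{-2}$.

We have $0\le\log Z\le N\log2+\beta\|\Xi\|^2/2$. Apply Cauchy–Schwarz on $\mathcal E^c$ and Jensen's inequality conditionally on $\mathcal E$ to get
$$NA_{N,K}(\beta)\le d\log\big(2\,\mathbb E[Z^{1/d}1_{\mathcal E}]\big)+C(1+\beta).\tag{4.17}$$

Linearize all $K+1$ patterns:
$$Z=\sum_\sigma\int e^{\sqrt{\beta/N}\,\sigma\cdot\Xi y}\,\gamma_{K+1}(dy).$$
For fixed $\sigma$, the integrand is proportional to a Gaussian density with unit covariance and mean $\sqrt{\beta/N}\,\Xi^\top\sigma$. On $\mathcal E$, at least half of its mass lies in the ball $|y|^2\le BN$. In this ball, all but the $r$ largest coordinates are bounded by $\theta\sqrt N$.

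Sum over the possible positions $\Lambda$ of these $r$ coordinates, and integrate them without restriction. On $\mathcal E$ we obtain $Z\le2\sum_\Lambda Z_\Lambda$, where
$$Z_\Lambda=\sum_\sigma e^{\frac\beta{2N}|\Xi_\Lambda^\top\sigma|^2}\int_{|y|^2\le BN,\ \max_\mu|y_\mu|\le\theta\sqrt N}e^{\sqrt{\beta/N}\,\sigma\cdot\Xi_{\Lambda^c}y}\,\gamma_{K+1-r}(dy).$$
By subadditivity of $x\mapsto x^{1/d}$,
$$\mathbb E[Z^{1/d}1_{\mathcal E}]\le2\sum_\Lambda\mathbb E[Z_\Lambda^{1/d}1_{\mathcal E_\Lambda}].\tag{4.18}$$

Fix $\Lambda$ and condition on a value of $\Xi_\Lambda$ in $\mathcal E_\Lambda$. By Lemma 6 with $\zeta=1/d$, replacing $\Xi_{\Lambda^c}$ by a Gaussian matrix changes $d\log\mathbb EZ_\Lambda^{1/d}$ by at most $CN\Delta$.

After this replacement, drop the bound on $\max_\mu|y_\mu|$. Then add $r-1$ Gaussian columns, integrating their hidden variables over the ball of squared radius $2r$. That ball is symmetric and has Gaussian mass at least $1/2$, so the added factor is at least $1/2$. The resulting partition function is therefore bounded by $2Z'_\Lambda$, where
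$$Z_\Lambda'=\sum_\sigma e^{\frac\beta{2N}|\Xi_\Lambda^\top\sigma|^2}\int_{|y|^2\le\lfloor B'N\rfloor}e^{\sqrt{\beta/N}\,\sigma\cdot Gy}\,\gamma_K(dy).$$

*Step 3: decomposition into homogeneous systems.* Take a $(1/d)$-net of the unit sphere of $\mathbb R^\Lambda$ with at most $(3d)^r$ points. For each $\sigma$, some point $w$ of the net satisfies
$$(1-1/d)\,|\Xi_\Lambda^\top\sigma|\le h\cdot\sigma,\qquad h=\Xi_\Lambda w,\qquad|h|\le(1+\delta)\sqrt N\le2\sqrt N .$$

Partition $[-2\sqrt N,2\sqrt N]$ into at most $Cd\log N$ intervals. Those inside $[-1,1]$ have length at most $1/d$, and those outside have relative length at most $1/d$. Group the sites into blocks according to the interval containing $h_i$.

Choosing one value in each interval gives a vector $\bar h$ that is constant on blocks and satisfies $|h-\bar h|\le3\sqrt N/d$. Let $S$ be the product of slices over these blocks that contains $\sigma$. By Cauchy–Schwarz, $\bar h\cdot\sigma\le|\bar h|\sqrt N\,m(S)$. Since $1/d\le\delta\le1$, it follows that
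$$|\Xi_\Lambda^\top\sigma|^2/N^2\le m(S)^2+C\delta .$$

Decompose the hidden integral into shells, and use (4.15) and monotonicity in the radius. As $\beta\delta\le\Delta$, we get
$$Z'_\Lambda\le e^{CN\Delta}\sum_{w,\,S,\,\rho}e^{N(\beta m(S)^2/2+\mathcal I(\rho))}\,Z_S(\beta\rho).\tag{4.19}$$
Here $\rho$ ranges over the multiples of $1/N$ in $(0,B']$, and $Z_S$ is the partition function of the system associated with $S$. The index set depends on $\Xi_\Lambda$ but not on $G$.

*Step 4: conclusion.* Fix a term of (4.19), and let $\tilde S,\tilde m$ be as in Lemma 4. Then $m(S)^2\le\tilde m^2+4/\tilde N$. Apply Proposition 3, and then (4.16) to the second network:
$$\frac{\beta m(S)^2}2+\mathcal I(\rho)+P_S(\beta\rho,0,0)\le\frac{\beta\tilde m^2}2+\mathcal I(\rho)+\tilde P_{\tilde S}(\beta\rho,0,0)+C\Delta\le\tilde A_{\tilde N,\tilde K}(\beta)+C\Delta .$$

Recall that $\mathbb EZ_S(t)^{1/d}=e^{NP_S(t,0,0)/d}$. Using subadditivity again in (4.19), and then (4.17) and (4.18), we find
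$$A_{N,K}(\beta)\le\tilde A_{\tilde N,\tilde K}(\beta)+C\Delta+\frac dN\log\mathcal N .$$
Here $\mathcal N$ is a bound on the number of choices of $(\Lambda,w,S,\rho)$. We may take
$$\mathcal N=(K+1)^r\,(3d)^r\,(N+1)^{Cd\log N}\,B'N .$$
By (4.1), $\frac dN\log\mathcal N\le C(1+\beta)^2d^2\log^2N/N\le C\Delta$. This proves (4.12).

*Step 5: different loads.* Consider Gaussian $\xi^\mu_i$ and $K\le K'$. Jensen's inequality and the exchangeability of the Gaussian patterns give, as in [1],
$$0\le A_{N,K'}(\beta)-A_{N,K}(\beta)\le\frac\beta2\,\frac{K'-K}{K'}\,\frac{\mathbb E\|\xi\|^2}N\le C\beta\,\frac{K'-K}N ,$$
where $\xi$ is the $N\times K'$ Gaussian matrix.

Use the equal-load case to compare the two given networks with networks of this type of size $N\tilde N$, having $K\tilde N$ and $\tilde KN$ Gaussian patterns respectively. The last display compares those two with each other, which completes the proof. ∎

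*Proof of Corollary 2.* We have $0\le A_{N,K}(\beta)/\beta-e_{N,K}\le(\log2)/\beta$. Letting $N\to\infty$ shows that $e(\alpha)$ exists and that $0\le A(\alpha,\beta)/\beta-e(\alpha)\le(\log2)/\beta$. Now apply Corollary 1 with $\beta=N^{1/6}(\log N)^{-1/2}$. ∎

## 5 Discussion and outlook

Theorem 2 is a quantitative substitute, for the Hopfield model, of the Guerra–Toninelli comparison between sizes. The remainder of the sum rule has no definite sign, but it is small at every temperature. The overlaps need not self-average. It is enough that they concentrate once the branching level of the two replicas is fixed, and Proposition 2 proves this for homogeneous systems, on average over the levels.

The Gaussian part of the argument also applies to the bipartite Sherrington–Kirkpatrick model, where $\sigma\in\{\pm1\}^N$ and $z\in\{\pm\sqrt{N/K}\}^K$. Two such systems with the same ratio $K/N$ are homogeneous and have $D(0,a,b)=0$. So (4.11) and (2.2) bound the difference of their pressures by $C(1+t)n^{-1/3}\log n$. This improves the exponent $1/4$ given for that model by [10].

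We do not claim that the exponent $1/3$ is optimal. It arises in our proof both from the cost of the hierarchical field and from the number of retained patterns, so a better exponent would require improving both steps. The true order of the corrections in the spin-glass phase remains open.

## A Quantitative universality of the quenched noise

The following is a version of the Carmona–Hu interpolation [11] with a cutoff on the hidden variables, as in [2]. We need it for fractional moments as well as for the logarithm.

**Lemma 6.** *Let $\beta\theta^2\le1$. Let $\nu$ be a nonzero finite measure on*
$$\{\pm1\}^N\times\big\{y\in\mathbb R^{K'}:|y|^2\le B'N,\ \max_\mu|y_\mu|\le\theta\sqrt N\big\},$$
*and put $L(Y)=\log\int e^{\sqrt{\beta/N}\,\sigma\cdot Yy}d\nu$. Let $Y$ have independent entries satisfying the moment conditions of Def. 1, and let $G$ be standard Gaussian. For $0<\zeta\le1$,*
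$$\Big|\frac1\zeta\log\mathbb Ee^{\zeta L(Y)}-\frac1\zeta\log\mathbb Ee^{\zeta L(G)}\Big|\le C\beta^2\theta^2B'N .$$
*The same bound holds for $|\mathbb EL(Y)-\mathbb EL(G)|$.*

*Proof.* Put $f=e^{\zeta L}/\zeta$. For the last assertion, put $f=L$ and $\zeta=0$. Let $Y_s=\sqrt s\,Y+\sqrt{1-s}\,G$, with $Y$ and $G$ independent.

Fix an entry $(i,\mu)$ of $Y_s$. Call it $x$, and call its $s$-derivative $\dot x$. The first three moments of $x$ do not depend on $s$, so
$$\mathbb E\dot x=\mathbb E\dot xx=\mathbb E\dot xx^2=0 .$$

Let $\omega$ be the Gibbs measure and put $T_\mu=e^{\zeta L}\omega(y_\mu^4)$. The derivatives of $L$ in $x$ are the cumulants of $\sqrt{\beta/N}\,\sigma_iy_\mu$. Hölder's inequality therefore gives $|\partial_x^4f|\le C(\beta/N)^2T_\mu$.

The cutoff gives $|\partial_xT_\mu|\le2\sqrt\beta\,\theta\,T_\mu\le2T_\mu$. So, as a function of $x$,
$$e^{-2|x|}T_\mu(0)\le T_\mu(x)\le e^{2|x|}T_\mu(0).$$

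Expand $\partial_xf$ to second order at $x=0$. The coefficients are independent of $(x,\dot x)$, so the polynomial part does not contribute to $\mathbb E[\dot x\,\partial_xf]$. Hence
$$|\mathbb E[\dot x\,\partial_xf]|\le C\frac{\beta^2}{N^2}\,\mathbb E\big[|\dot x||x|^3e^{2|x|}\big]\,\mathbb ET_\mu(0)\le C\frac{\beta^2}{N^2}\Big(\frac1{\sqrt s}+\frac1{\sqrt{1-s}}\Big)\mathbb ET_\mu(x).$$

Sum over $i$ and $\mu$, using $\sum_\mu y_\mu^4\le\theta^2B'N^2$. This gives
$$\Big|\frac d{ds}\mathbb Ef(Y_s)\Big|\le C\beta^2\theta^2B'N\Big(\frac1{\sqrt s}+\frac1{\sqrt{1-s}}\Big)\mathbb Ee^{\zeta L(Y_s)} .$$
Divide by $\mathbb Ee^{\zeta L(Y_s)}$ and integrate over $s\in[0,1]$. ∎

## References

[1] E. Agliari, A. Barra, P. Bianco, A. Fachechi, D. Pallara, *The infinite volume limit of the Hopfield neural networks in the replica-symmetric regime*, arXiv:2409.10145.

[2] A. Ali, J. Boursier, H.-B. Chen, F.-H. Ho, V. Issa, J.-C. Mourrat, *Free energy of the Hopfield model*, arXiv:2611.03306.

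[3] D. J. Amit, H. Gutfreund, H. Sompolinsky, *Statistical mechanics of neural networks near saturation*, Ann. Phys. 173 (1987).

[4] P. M. Aronow, P. Lopatto, *Quantitative Parisi formulas and fluctuations in the Sherrington–Kirkpatrick model*, arXiv:2609.09103.

[5] J. Barbier, N. Macris, *The adaptive interpolation method: a simple scheme to prove replica formulas in Bayesian inference*, Probab. Theory Relat. Fields 174 (2019).

[6] A. Barra, F. Durante, *Existence of the thermodynamic limit for the Hopfield model*, arXiv:2610.41938.

[7] J. Boursier, J.-C. Mourrat, *Free energy of non-convex multi-species Ising spin glasses with external fields*, arXiv:2610.18350.

[8] H. J. Brascamp, E. H. Lieb, *On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems*, J. Funct. Anal. 22 (1976).

[9] F. Camilli, P. Contucci, E. Mingione, *The solution of the Hopfield model with Gaussian patterns*, arXiv:2610.32618.

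[10] F. Camilli, P. Contucci, E. Mingione, *Interpolation is all you need: mean-field spin-glasses beyond convexity*, arXiv:2612.24240.

[11] P. Carmona, Y. Hu, *Universality in Sherrington–Kirkpatrick's spin glass model*, Ann. Inst. H. Poincaré Probab. Statist. 42 (2006).

[12] H.-B. Chen, F.-H. Ho, V. Issa, *A formula for the free energy of non-convex vector spin glasses*, arXiv:2610.18744.

[13] R. Eldan, *Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation*, Probab. Theory Relat. Fields 176 (2020).

[14] F. Guerra, *Broken replica symmetry bounds in the mean field spin glass model*, Commun. Math. Phys. 233 (2003).

[15] F. Guerra, F. L. Toninelli, *The thermodynamic limit in mean field spin glass models*, Commun. Math. Phys. 230 (2002).

[16] F.-H. Ho, *Convergence of the free energy of vector spin glasses with non-convex interactions*, arXiv:2609.39307.

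[17] J. J. Hopfield, *Neural networks and physical systems with emergent collective computational abilities*, Proc. Natl. Acad. Sci. USA 79 (1982).

[18] J.-C. Mourrat, *Nonconvex interactions in mean-field spin glass models*, Probab. Math. Phys. 2 (2021).

[19] M. Talagrand, *Rigorous results for the Hopfield model with many patterns*, Probab. Theory Relat. Fields 110 (1998).

[20] R. Vershynin, *High-Dimensional Probability*, Cambridge University Press, 2018.
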